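# List recovery at capacity: explicit codes, efficient decoding, and linear-degree extractors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct explicit capacity-achieving list-recoverable codes for every input list size $\ell$. They have alphabet size $\mathrm{poly}(\ell)$, output list size $\ell^{O(\log\log\ell)}$, and construction and encoding time $\mathrm{poly}(n,\log\ell)$. As a consequence we obtain explicit constant-error extractors with the optimal seed length $\log N+O(1)$ for every min-entropy $k$, extracting $\Omega(k/\log k)$ bits.

We also give a random ensemble that meets the Elias bound for list recovery and is decodable in time $\mathrm{poly}(n,\ell)$. Finally, for fixed $\ell$ and gap to capacity $\varepsilon$, we give explicit, efficiently decodable codes with output list size $O((\ell/\varepsilon)\log(2/\varepsilon))$.

## 1. Introduction

A code $C\subseteq\Sigma^n$ is *$(\rho,\ell,L)$-list-recoverable* if, for all $S_1,\dots,S_n\subseteq\Sigma$ of size at most $\ell$, at most $L$ codewords $c$ satisfy $c_i\in S_i$ for at least $(1-\rho)n$ indices $i$. Its rate is $\log|C|/(n\log|\Sigma|)$. Logarithms are base 2 unless indicated.

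Random codes of rate $R=1-\rho-\varepsilon$ achieve $L=O(\ell/\varepsilon)$, the *Elias bound*, over alphabets of size $\ell^{O(1/\varepsilon)}$. Linear codes need $L\ge\ell^{\Omega(R/\varepsilon)}$ [CZ, LMS, LS]. Komech and Mosheiff [KM] reached the Elias bound with polynomially many random bits, but gave no decoding algorithm.

### 1.1 Best previous explicit results

**Fixed $\ell$.** Brakensiek, Chen, Cheraghchi, Goyal, Guruswami, Putterman and Zhang [B+] achieve $L=O((\ell/\varepsilon^2)\log(\ell/\varepsilon))$. They construct sets of rate $1-\varepsilon$ that meet every $r$-dimensional subspace in $O(\min\{r^2,r\log(r/\varepsilon)\}/\varepsilon)$ points, and they ask whether $O(r/\varepsilon)$ is achievable explicitly.

**Growing $\ell$.** Applications in pseudorandomness need $\ell$ to be polynomial or superpolynomial in $n$. For fixed $\varepsilon$, the following were known.

- Folded Reed–Solomon codes achieve capacity with alphabet and list size $(n\log\ell)^{O(\log\ell)}$ [GR].
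- With more folding they achieve $L=\mathrm{poly}(\ell)$, over an alphabet exponential in $\ell$ [BCDZ].
- Concatenation reduces the alphabet to $\mathrm{poly}(\ell)$ [KRSW], but the search for inner codes is not polynomial time when $\ell$ is large.
- The codes of Guruswami, Umans and Vadhan [GUV] have $L=O(\ell)$, but vanishing rate.

**Extractors.** A *strong $(k,\varepsilon)$-extractor* is a map $\mathrm{Ext}:\{0,1\}^N\times\{0,1\}^d\to\{0,1\}^{m}$ such that $(Y,\mathrm{Ext}(X,Y))$ is $\varepsilon$-close to uniform whenever $X$ has min-entropy at least $k$ and $Y$ is uniform and independent of $X$. Necessarily $d\ge\log(N-k)-O(1)$ [RT].

For constant error, Zuckerman [Zuc] achieved $d=\log N+O(1)$, that is, *linear degree*, when $k=\Omega(N)$. For smaller $k$, known seed lengths are $\log N+O(\log k)$ [GUV] and $(1+\alpha)\log N$ for any constant $\alpha>0$ [SU]. The extractors of [TZS] come close to linear degree but output only about $k/\sqrt N$ bits. To our knowledge, no explicit linear-degree extractor with output length $k^{\Omega(1)}$ was known even for $k=N^{0.99}$.

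### 1.2 New results

Fix $\rho\in[0,1)$ and $0<\varepsilon<1-\rho$. Implied constants in Theorems 1–3 depend only on $\rho$ and $\varepsilon$.

**Theorem 1 (explicit codes for all list sizes).** For all $n\ge1$ and $\ell\ge4$ there is a $(\rho,\ell,\ell^{O(\log\log\ell)})$-list-recoverable code of length $n$ and rate at least $1-\rho-\varepsilon$, with $\ell\le|\Sigma|\le\ell^{O(1)}$. It can be constructed and encoded deterministically in time $\mathrm{poly}(n,\log\ell)$. It can be list-recovered deterministically in time $\ell^{O(\log\log\ell)}\mathrm{poly}(n)$.

**Theorem 2 (linear-degree extractors for every entropy).** For each constant $\varepsilon>0$ there is $c>0$ such that, for all $2\le k\le N$, there is a $\mathrm{poly}(N)$-time strong $(k,\varepsilon)$-extractor on $N$ bits with seed length $\log N+O(1)$ and output length $\lfloor ck/\log k\rfloor$.

**Theorem 3 (the Elias bound with efficient decoding).** For all $n\ge1$ and $L\ge\ell\ge2$, one can sample in time $\mathrm{poly}(n,\ell)$ a code of length $n$, alphabet size $\ell^{O(1)}$, and rate at least
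$$1-\rho-\frac{\ell}{L+1}-\varepsilon .$$
It is encodable in time $\mathrm{poly}(n,\ell)$. With probability at least $1-2^{-n}$, it is $(\rho,\ell,L)$-list-recoverable and a deterministic $\mathrm{poly}(n,\ell)$-time algorithm finds the list for every input.

This is the trade-off of [KM] for large alphabets, now with efficient decoding.

**Theorem 4 (explicit codes near the Elias bound).** Fix $\ell\ge1$ as well. For all large $n$ there is a $(\rho,\ell,L)$-list-recoverable code of length $n$ and rate at least $1-\rho-\varepsilon$, over an alphabet independent of $n$, with
$$L\le C\,\frac{\ell}{\varepsilon}\,\log\frac{2(1-\rho)}{\varepsilon}$$
for an absolute constant $C$. Construction, encoding and list recovery take deterministic time $\mathrm{poly}(n)$.

The dependence on $\ell$ in Theorem 4 is optimal, and the Elias bound is met when $1-\rho=O(\varepsilon)$. Along the way, Lemma 8 answers the question of [B+] for constant $r,\varepsilon$ over every fixed finite field.

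Three gaps to random constructions remain: the $\log\log\ell$ in Theorem 1, the $\log k$ in Theorem 2, and the logarithm in Theorem 4.

## 2. Interpolation over a constant-size field

In Sections 2, 3 and 5, put
$$\gamma=1/\lceil10/\varepsilon\rceil,\qquad \tau=1-\rho-\gamma\ge9\gamma .$$
Fix an odd prime $r>20/\gamma$ and let $q=r^2$. In constant characteristic, irreducible polynomials can be constructed [Sho], and univariate polynomials factored (Berlekamp), in deterministic polynomial time.

### 2.1 The curves

Let $F=\mathbb F_q(x_1,\dots,x_h)$ be the Garcia–Stichtenoth function field defined by
$$x_{i+1}^r+x_{i+1}=\frac{x_i^r}{x_i^{r-1}+1}.\tag{1}$$
We use these facts from [GS].

- The pole of $x_1$ is totally ramified, giving a rational place $P_\infty$.
- Every place $x_1=a\in\mathbb F_q$ with $a^r+a\ne0$ splits completely. This gives $n=r^h(r-1)$ rational places $P_1,\dots,P_n$.
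- The genus satisfies $g\le r^h$, so $g\le\gamma n/20$.

Write $\mathcal L(t)$ for the Riemann–Roch space of $tP_\infty$. It has dimension at least $t+1-g$, and each nonzero element has at most $t$ zeros, counted with multiplicity. By [S+], a basis can be computed in time $\mathrm{poly}(n,t)$. We express its elements as $\mathbb F_q(x_1)$-combinations of the monomials $x_2^{e_2}\cdots x_h^{e_h}$ with $0\le e_i<r$.

Consider a solution $(a_1,\dots,a_h)$ of (1) over $\overline{\mathbb F}_q$ with $a_1^r+a_1\ne0$. Inductively, each right side of (1) is finite and nonzero there. Since $Y^r+Y$ has derivative 1, the monomials above form a local integral basis. Thus the solution defines a place with residue field $\mathbb F_q(a_1,\dots,a_h)$. Hensel lifting and substitution efficiently expand any element of $\mathcal L(t)$ as a power series in $x_1-a_1$.

**An explicit place of any odd degree $\kappa$.** The additive map $y\mapsto y^r+y$ is a bijection of $\mathbb F_{r^\kappa}$: if $y^r=-y$, then $y=y^{r^\kappa}=-y$, so $y=0$. Choose a nonzero $a_1$ generating $\mathbb F_{r^\kappa}$ over $\mathbb F_r$, and solve (1) successively in that field. This gives a place $E$ with residue field $\mathbb F_q(a_1)=\mathbb F_{q^\kappa}$.

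**Parameters.** For $n$ above a constant $n_0$, the prime number theorem gives an odd prime $\kappa\in[(\tau-3\gamma)n,(\tau-2\gamma)n]$. Put $\alpha=\kappa+2g$. Then
$$\alpha-g\ge\gamma n,\qquad (1+\gamma)\alpha\le\tau n.\tag{2}$$
Since $\alpha-\kappa>2g-2$, Riemann–Roch shows that both of the following linear maps are onto:

- evaluation at $E$, from $\mathcal L(\alpha)$ to $\mathbb F_{q^\kappa}$;
- the first $\kappa$ power-series coefficients at $P_1$, from $\mathcal L(\alpha)$ to $\mathbb F_q^\kappa$.

Fix a linear right inverse of each. Also $\alpha<n$, so evaluation at $P_1,\dots,P_n$ is injective on $\mathcal L(\alpha)$.

**Other block lengths.** It suffices to treat these values of $n$, with agreement $\tau n$. Given a target length $n'$, take the least such $n\ge\max(n_0,n'/\gamma)$. Append fewer than $n'\le\gamma n$ zero symbols and bundle the result into $n'$ equal blocks of $O(1)$ symbols.

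Lists for blocks project to lists for symbols. Agreement in $(1-\rho)n'$ blocks gives agreement in at least $\tau n$ original positions. The rate drops by at most $\gamma$, and the alphabet size is raised to a constant power.

### 2.2 The interpolation lemma

Let $\nu$ be the least integer with $(3/2)^\nu>\ell/\gamma$, and put
$$s=4\nu/\gamma,\qquad D=s+\nu,\qquad m=s/\gamma .$$
All four numbers are $\Theta(\log\ell)$.

A polynomial has *multiplicity at least $\nu$* at a point if all its Hasse derivatives of order less than $\nu$ vanish there. The following lemma uses the multivariate interpolation method of [PV, GR, GP].

**Lemma 5.** Let $T_1,\dots,T_n\subseteq\mathbb F_q^s$ have size at most $\ell$. In time $\mathrm{poly}(n,\ell)$ one can find a nonzero $Q\in F[Y_1,\dots,Y_s]$, of degree at most $D$ and with coefficients in $\mathcal L(D\alpha)$, with the following property. If $f\in\mathcal L(\alpha)^s$ and $f(P_i)\in T_i$ for at least $\tau n$ indices $i$, then $Q$ has multiplicity at least $\nu$ at $f$.

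*Proof.* Seek $Q=\sum_{|e|<D}c_eY^e$ with $c_e\in\mathcal L((D-|e|)\alpha)$. By (2), the space of such polynomials has $\mathbb F_q$-dimension at least
$$\gamma n\sum_{|e|<D}(D-|e|)=\gamma n\binom{D+s}{s+1}.$$

Let $\pi_i$ be a local parameter at $P_i$. For every $i$ and every $y\in T_i$, require
$$Q\in(\pi_i,Y_1-y_1,\dots,Y_s-y_s)^s .$$
These are at most $n\ell\binom{2s}{s+1}$ homogeneous linear conditions. Moreover,
$$\binom{D+s}{s+1}\Big/\binom{2s}{s+1}\ge\Big(1+\frac{\nu}{2s}\Big)^s=\Big(1+\frac\gamma8\Big)^{4\nu/\gamma}\ge(3/2)^\nu>\ell/\gamma .$$
So a nonzero solution exists. The system has $2^{O(s)}n$ unknowns and equations.

For $|e|<\nu$, the function $Q^{(e)}(f)$ lies in $\mathcal L(D\alpha)$. It vanishes to order at least $s-\nu$ at each agreeing place. Since
$$(s-\nu)\tau n\ge(s-\nu)(1+\gamma)\alpha>D\alpha,$$
it is zero. ∎

## 3. Proof of Theorem 1

We encode $m$ functions side by side. By Lemma 5, any $s$ of them satisfy a low-degree relation on the output list. We constrain their values at $E$ so that few messages can satisfy all these relations.

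The constraint is the evasive variety of Dvir–Lovett and Dvir–Kollár–Lovett [DL, DKL]. We give a direct proof of the bound we need.

**Lemma 6.** Let $\beta_1,\dots,\beta_m$ be distinct elements of a finite field $\mathbb K$, and let $d_1,\dots,d_m>D$ be distinct primes. Put
$$U=\Big\{y\in\mathbb K^m:\ \sum_{a=1}^m\beta_a^{\,j}\,y_a^{d_a}=0\ \text{ for }0\le j<s\Big\}.$$
Let $\Lambda\subseteq U$. Suppose that for every $s$-set $J\subseteq[m]$, some nonzero polynomial $Q_J$ of degree at most $D$ in the variables $(Y_a)_{a\in J}$ vanishes on $\Lambda$. Then $|\Lambda|\le4^m\prod_ad_a$.

*Proof.* Give $Y_a$ weight $1/d_a$, and put $u_a=Y_a^{d_a}$, which has weight 1. Call a monomial *reducible* if it agrees on $\Lambda$ with a linear combination of monomials of strictly smaller weight. Multiples of reducible monomials are reducible.

Distinct monomials of degree at most $D$ have distinct weights. Indeed, $\sum_a(e_a-e'_a)/d_a=0$ forces $d_a\mid e_a-e'_a$ for all $a$, hence $e=e'$. So $Q_J$ has a unique heaviest monomial. That monomial is reducible and divides $\prod_{a\in J}u_a$. Hence this product is reducible.

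We claim that every $u^e$ with $|e|=s$ is reducible. Use downward induction on the size of the support $A$ of $e$. The case $|A|=s$ was just proved.

If $|A|<s$, choose $a\in A$ with $e_a\ge2$, and let $p(z)=\prod_{c\in A\setminus\{a\}}(z-\beta_c)$. On $U$ we have $\sum_cp(\beta_c)u_c=0$. This expresses $u_a$ as a combination of the $u_c$ with $c\notin A$. Therefore $u^e$ is a combination of the monomials $u^eu_c/u_a$ with $c\notin A$. These have the same weight and larger support, which proves the claim.

Weights are nonnegative integer multiples of $1/\prod_ad_a$, so repeated reduction terminates. Every polynomial therefore agrees on $\Lambda$ with a combination of the monomials in
$$\mathcal B=\{Y^{e'}u^e:\ 0\le e'_a<d_a\text{ for all }a,\ |e|<s\}.$$
Every function on $\Lambda$ is given by a polynomial. Thus $|\Lambda|\le|\mathcal B|\le4^m\prod_ad_a$. ∎

**The exponents.** Take $\mathbb K=\mathbb F_{q^\kappa}$. We need $m$ primes larger than $\max(m,q)\ge D$ that do not divide $q^\kappa-1$.

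Fewer than $\kappa$ primes larger than $q$ divide $q^\kappa-1$. Each is $1$ modulo $\kappa$, because $\kappa$ is prime. So at most $\min(\kappa,x/\kappa)\le\sqrt x$ of them are at most $x$. By Chebyshev's estimate, suitable primes $d_a=O(m^2)$ exist and can be found by search. Each map $y\mapsto y^{d_a}$ is a bijection of $\mathbb K$, inverted by exponentiation.

**The code.** A message is a vector $(y_1,\dots,y_{m-s})\in\mathbb K^{m-s}$.

1. Extend it uniquely to $y\in U$ by solving a Vandermonde system and taking $d_a$-th roots.
2. Lift each $y_a$ to $f_a\in\mathcal L(\alpha)$ with $f_a(E)=y_a$.
3. Output $(f(P_1),\dots,f(P_n))\in(\mathbb F_q^m)^n$, where $f=(f_1,\dots,f_m)$.

If $|\mathbb K|<m$, append zeros in step 1 instead. The whole code then has at most $m^m$ words, so the claimed list size and decoding time are trivial.

The alphabet has size $q^m$, which lies between $\ell$ and $\ell^{O(1)}$. Construction and encoding take time $\mathrm{poly}(n,m)$. The rate is
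$$\frac{(m-s)\kappa}{mn}\ge(1-\gamma)(\tau-3\gamma)\ge\tau-4\gamma .$$
After the change of block length, it is at least $1-\rho-6\gamma\ge1-\rho-\varepsilon$.

**The list size.** Given input lists, let $\Lambda\subseteq U$ correspond to the codewords with at least $\tau n$ agreements. For each $s$-set $J$, apply Lemma 5 to the lists projected onto $J$.

Divide the resulting polynomial by a coefficient of least valuation at $E$, and reduce at $E$. This gives a nonzero $Q_J$ over $\mathbb K$, of degree at most $D$, that vanishes on $\Lambda$. Lemma 6 gives
$$|\Lambda|\le m^{O(m)}=\ell^{O(\log\log\ell)} .$$

**Decoding.** The rewriting in Lemma 6 uses only the $Q_J$ and the equations of $U$, and it never increases weight. Apply it to $Y_aB$ for all $a$ and all $B\in\mathcal B$. Only monomials of weight at most $2m+1$ occur, and there are $m^{O(m)}$ of these.

We obtain matrices $M_a$ such that, for every $y\in\Lambda$, the nonzero vector $v=(B(y))_{B\in\mathcal B}$ satisfies $M_av=y_av$. Let $\omega$ have degree $m$ over $\mathbb K$. Then $\sum_a\omega^{a-1}y_a$ determines $y$ and is an eigenvalue of $\sum_a\omega^{a-1}M_a$. Find all eigenvalues in $\mathbb K(\omega)$ and test the corresponding words. This takes time $m^{O(m)}\mathrm{poly}(n)$. ∎

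## 4. Proof of Theorem 2

We use Zuckerman's theorem [Zuc]: *for all constants $\beta,\delta>0$ there is a polynomial-time strong $(\beta b,\delta)$-extractor on $b$ bits with seed length $\log b+O(1)$ and output length at least $\beta b/2$.*

Assume $\varepsilon<1$ and put $\delta=\varepsilon/5$. Apply Theorem 1 with radius $1-\delta$, rate at least $\delta/2$, and $\ell=2^t$. Symbols can be written with $b=\Theta(t)$ bits, and $\log L=O(t\log t)$.

We may assume $k$ exceeds a large constant, since otherwise a small $c$ makes the output empty. Choose $t=\Theta(k/\log k)$ so that $L2^{-k}\le\delta$. Let $n$ be the least power of two with $n\ge2N/(\delta t)$. The code has at least $2^{\delta tn/2}\ge2^N$ words, so it gives an efficient encoding $C$ of $\{0,1\}^N$.

Let $Z$ be Zuckerman's extractor on $b$ bits for min-entropy $t-1=\Omega(b)$ and error $\delta$. Define
$$\mathrm{Ext}(x,(i,y))=Z(C(x)_i,y).$$
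The seed length is $\log n+\log b+O(1)=\log N+O(1)$. The output length is $\Omega(t)=\Omega(k/\log k)$.

Let $X$ have min-entropy at least $k$, and put
$$S_i=\{z:\Pr[C(X)_i=z]>1/\ell\},\qquad p_i=\Pr[C(X)_i\in S_i].$$
Since $|S_i|\le\ell$, all but $L$ messages agree with these lists in fewer than $\delta n$ positions. Hence $\mathbb E_i\,p_i\le\delta+L2^{-k}\le2\delta$.

If $p_i\le1/2$, then $C(X)_i$ conditioned on avoiding $S_i$ has min-entropy at least $t-1$. So $(Y,Z(C(X)_i,Y))$ is within $p_i+\delta$ of uniform. If $p_i>1/2$, its distance from uniform is at most $1<2p_i$. Averaging over $i$, the error is at most $2\,\mathbb E_i\,p_i+\delta\le\varepsilon$. ∎

## 5. Proof of Theorem 3

Keep the notation of Section 2. Let $\pi=x_1-x_1(P_1)$, and expand $f\in\mathcal L(\alpha)^m$ at $P_1$ as $\sum_jz_j\pi^j$, with $z_j\in\mathbb F_q^m$. Given lists $S_i\subseteq\mathbb F_q^m$, call $f$ *close* if $f(P_i)\in S_i$ for at least $\tau n$ indices.

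**Lemma 7.** From the lists and a prefix $(z_0,\dots,z_{j-1})$ with $j<\kappa$, one can compute in deterministic time $\mathrm{poly}(n,\ell)$ a set $Z\subseteq\mathbb F_q^m$ with $|Z|<q^s$. It contains the next coefficient $z_j$ of every close $f$ with that prefix.

*Proof.* Put $p=\sum_{i<j}z_i\pi^i$. For each of the $q^{m+s-1}=\mathrm{poly}(\ell)$ Toeplitz matrices $A\in\mathbb F_q^{s\times m}$, let $Q_A$ be given by Lemma 5 for the lists $AS_i$.

Divide $Q_A(Ap+\pi^jY)$ by the largest power of $\pi$ dividing all its coefficients, and reduce modulo $\pi$. This gives a nonzero $\overline Q_A\in\mathbb F_q[Y]$ of degree at most $D$. The power removed is at most $D\alpha+jD$, so polynomial precision suffices.

If $f$ is close and has the given prefix, then $\overline Q_A$ has multiplicity at least $\nu$ at $Az_j$. Let $Z_A$ be the set of all points of multiplicity at least $\nu$.

The multiplicities of a nonzero polynomial of degree at most $D$ on $\mathbb F_q^s$ sum to at most $Dq^{s-1}$ [DKSS]. Since $D/\nu=1+4/\gamma<q/2$, we have $|Z_A|<q^s/2$.

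Set $Z=\{z:Az\in Z_A\text{ for all }A\}$, and suppose $|Z|\ge q^s$. For a random Toeplitz $A$ and any $z\ne0$, the vector $Az$ is uniform. So independent uniform $z,z'\in Z$ satisfy $Az=Az'$ with probability at most $2q^{-s}$. By Cauchy–Schwarz, some $A$ has $|AZ|\ge q^s/2$, a contradiction. ∎

We now prune prefixes by hashing, following the idea of the hierarchical evasive sets of Guruswami and Xing [GX].

**The code.** Put
$$T=2(\ell+1)n/\gamma,\qquad w=\Big\lceil\frac{\ell mn}{L+1}\Big\rceil+2n+\nu .$$
Note that $T\le q^{n+\nu}$. Choose independent, $T$-wise independent random functions $H,H'$ on strings over $\mathbb F_q$ of length at most $mn$. Their values lie in $\mathbb F_q^{2s}$ and $\mathbb F_q^w$ respectively. Truncated random polynomials of degree less than $T$ over an extension field suffice.

A message $x$ has $(m-2s)\kappa-w$ symbols from $\mathbb F_q$. (If this is not positive, the claimed rate is not positive either.) Split $(x,H'(x))$ into blocks $a_0,\dots,a_{\kappa-1}\in\mathbb F_q^{m-2s}$, and set
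$$z_j=(a_j,\,H(a_0,\dots,a_j)).\tag{3}$$
Lift $(z_0,\dots,z_{\kappa-1})$ to $f\in\mathcal L(\alpha)^m$ and output $(f(P_i))_{i\le n}$.

Since $2n+\nu+1\le sn=\gamma mn$, the rate is at least $\tau-6\gamma-\ell/(L+1)$. After the change of block length, it is at least $1-\rho-8\gamma-\ell/(L+1)$.

**Few prefixes survive.** Fix the lists, which we may assume nonempty. Lemma 7 defines a tree of prefixes with branching at most $q^s$, independent of $H$ and $H'$. Call a node *live* if all its entries satisfy (3).

If at least $T$ non-root nodes are live, then some rooted subtree with exactly $T$ non-root nodes is live. Encoding subtrees by depth-first traversals shows that there are at most $(4q^s)^T$ such subtrees.

Distinct live nodes give distinct inputs to $H$, so each subtree is live with probability at most $q^{-2sT}$. The total probability is at most
$$(4q^{-s})^T\le q^{-sT/2}=q^{-(\ell+1)mn}.$$
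There are at most $q^{\ell mn}$ choices of lists. Except with probability $q^{-mn}$, every choice therefore has fewer than $T$ live non-root nodes. Fix such an $H$.

The decoder explores the live nodes and tests the leaves at depth $\kappa$. It finds every close codeword in time $\mathrm{poly}(n,\ell)$.

**The list size.** If $L\ge T$ we are done. Otherwise, any given $L+1$ live leaves all satisfy the $H'$ constraint with probability at most $q^{-w(L+1)}$. A union bound over lists and leaves gives probability at most
$$q^{\ell mn}(Tq^{-w})^{L+1}\le q^{-n}.$$
The total failure probability is at most $2^{-n}$. ∎

## 6. Proof of Theorem 4

This section has its own notation. We apply a small nonlinear hash to many linear views of the message, as in [B+]. Two further ingredients improve the bound. First, an optimal evasive set ensures that a typical view keeps half the candidates distinct. Second, our views preserve the structure imposed by the input lists, so the candidates have few degrees of freedom in each view.

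### 6.1 Optimal subspace-evasive sets

We combine a dimension count, in the spirit of the generic constructions of [BBK], with Kronecker substitution.

**Lemma 8.** Fix a finite field $\mathbb F$ and integers $b\ge2$ and $M\ge1$. For all large $t$ there is a $\mathrm{poly}(t)$-time map $G:\mathbb F^{(b-1)t}\to\mathbb F^t$ such that any $c\le M$ distinct points of its graph span dimension at least $c/b$.

Taking $M=br+1$ gives a set of rate $1-1/b$ that meets every $r$-dimensional subspace in at most $br$ points.

*Proof.* Let $G_g$ be the polynomial of degree less than $M$ in $b-1$ variables with coefficient vector $g\in\overline{\mathbb F}^A$, where $A$ is the number of monomials. Call $g$ *bad* if its graph over $\overline{\mathbb F}$ contains $c\le M$ distinct points whose $\mathbb F$-span has dimension $e<c/b$.

Such points have the form $\sum_{j\le e}\lambda_{ij}v_j$, with $\lambda\in\mathbb F^{c\times e}$ and $v_j\in\overline{\mathbb F}^b$. There are finitely many choices of $c,e,\lambda$. For each, the vectors $v_j$ have $be$ parameters.

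Passing through $c$ points with distinct arguments imposes $c$ independent affine-linear conditions on $g$, by interpolation. The pairs $(v,g)$ therefore form a constructible set of dimension at most $be+A-c<A$. Hence some nonzero polynomial $P$ vanishes on all bad $g$. Multiplying by its Galois conjugates, we may take $P$ over $\mathbb F$. It does not depend on $t$.

Identify $\mathbb F^t$ with a field $\mathbb F(\theta)$ of degree $t$. Put $\Delta=\lfloor t^{1/A}\rfloor$ and
$$g=(\theta,\theta^\Delta,\dots,\theta^{\Delta^{A-1}}).$$
For large $t$ we have $\Delta>\deg P$. Then $P(Z,Z^\Delta,\dots,Z^{\Delta^{A-1}})$ is a nonzero polynomial of degree less than $t$, so $P(g)\ne0$. Take $G=G_g$. ∎

### 6.2 Linear views keep half the points

**Lemma 9.** Let $\mathbb F$ be a prime field, $b\ge2$, and $T=\lceil6\log(8b)\rceil$. Let $S\subseteq\mathbb F^N$ be such that every $S'\subseteq S$ spans dimension at least $|S'|/b$. Let $K$ be a random subspace with
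$$\mathbb E\dim(W\cap K)\le\frac{\dim W}{2T}\qquad\text{for all subspaces }W\subseteq\mathrm{span}(S).$$
Then $\mathbb E\,|S\bmod K|\ge|S|/2$.

*Proof.* Put $\eta=1/(2T)$, and let $H$ denote Shannon entropy.

*Step 1.* We show that every random variable $X$ on $\mathrm{span}(S)$ satisfies
$$\Phi(X):=(1-\eta)H(X)-\mathbb E_KH(X\bmod K)\le0 .$$
This is the discrete Brascamp–Lieb inequality used in [BCDZ]. We prove it by a doubling argument of the kind used in [GGMT].

By compactness, choose a maximizer $X$ of $\Phi$ with the largest entropy. Let $X_1,X_2$ be independent copies, and put $Y=X_1+X_2$. The chain rule gives
$$2H(X)=H(Y)+H(X_1\mid Y),$$
$$2H(X\bmod K)\ge H(Y\bmod K)+H(X_1\bmod K\mid Y).$$
Thus $2\Phi(X)\le\Phi(Y)+\mathbb E_y\Phi(X_1\mid Y=y)$, so $Y$ is also a maximizer.

It follows that $H(Y)\le H(X)=H(Y\mid X_2)$, so $Y$ is independent of $X_2$. The law of $X$ is then invariant under differences of its support points. Hence $X$ is uniform on a coset of a subspace $W$, and the hypothesis for $W$ gives $\Phi(X)\le0$.

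Say that $x$ *collides in $B$* if $x-y\in K$ for some $y\in B\setminus\{x\}$. For $X$ uniform on $B$, the entropy lost modulo $K$ is at least the fraction of points that collide in $B$. So every nonempty $B\subseteq S$ has a point that collides in $B$ with probability at most $\eta\log|B|$.

*Step 2.* We show that every nonempty $S'\subseteq S$ has a point that collides in $S'$ with probability less than $1/2$. Suppose not.

Draw independent copies $K_1,\dots,K_T$ of $K$. Start with the empty graph on $S'$, and in round $i$ join all pairs whose difference lies in $K_i$. Call a component *small* if it has fewer than $8b$ points.

By Step 1, each small component has a point that collides inside it with probability at most $\eta\log(8b)\le1/4$. So the component merges with another in the next round with probability at least $1/4$. A newly formed small component uses at least two old small components. The expected number of small components therefore falls by a factor of at least $8/7$ per round.

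Put $W=\mathrm{span}(S')$. After $T$ rounds, the expected number of all components is at most
$$(7/8)^T|S'|+\frac{|S'|}{8b}\le\frac{|S'|}{4b}\le\frac{\dim W}{4}.$$
But $W$ is spanned by one point from each component together with the spaces $W\cap K_i$. Taking expectations gives $\dim W\le\frac14\dim W+\frac12\dim W$, which is impossible since $\dim W>0$.

*Step 3.* By Step 2, order $S$ so that each point collides with a later point with probability less than $1/2$. Each class modulo $K$ has exactly one last point, and the lemma follows. ∎

### 6.3 The construction

We use explicit expanders [Alo]. For every $\lambda>0$ there are arbitrarily large $d$ such that, for all large $n$, one can construct in polynomial time a $d$-regular bipartite multigraph on $n+n$ vertices satisfying
$$\mathbb E_u\big(\mathbb E_{v\sim u}f(v)-\mathbb Ef\big)^2\le\lambda^2\,\mathbb Ef^2\tag{4}$$
for every real function $f$ on the right side.

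Put
$$\tau=1-\rho,\quad b=\lceil8\tau/\varepsilon\rceil,\quad T=\lceil6\log(8b)\rceil,\quad \sigma=\frac1{4T},\quad M=\lceil76\,Tb\ell/\tau\rceil .$$
We will show that output lists have size less than $M$. Since $9\le b\le9\tau/\varepsilon$, this gives the bound in Theorem 4.

Choose the following in order.

1. Let $\lambda_1=\tau/(2b^2M)$, with a corresponding degree $d_1\ge b/\tau$. Put $k=\lfloor(1-1/b)\tau d_1\rfloor$, so that $k\ge(1-2/b)\tau d_1$. Let $\mathbb F=\mathbb F_p$ for a prime $p\ge d_1$.
2. Let $C_0$ be the family from Theorem 1 with radius $1/(2b)$, rate at least $1-1/b$, and input list size $\max\{(2\ell)^{d_1},p^b\}$. Write its symbols as strings of length $w_0$ over $\mathbb F$. This costs a factor of at most $1+1/b$ in length.
3. Let $C_1$ be an explicit family of systematic $\mathbb F$-linear codes of rate at least $1-1/b$ and constant relative distance $\delta>0$. Standard concatenated codes suffice.
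4. Let $\lambda_2=\sigma\sqrt{\delta p^{-M^2}}/M$, with a corresponding degree $d_2$.
5. Let $s$ be a large multiple of $d_2w_0$, and put $s'=8Ts/d_2$.

A *block* is a $k\times s$ matrix over $\mathbb F$, and a *piece* is a $k\times s'$ matrix.

**Lemma 10.** For large $s$, the following exist.

(a) Linear maps $\pi_1,\dots,\pi_{d_2}:\mathbb F^s\to\mathbb F^{s'}$, acting on blocks row by row, such that $\mathbb E_j\dim(W\cap\ker\pi_j)\le\sigma\dim W$ for every space $W$ of blocks with $\dim W\le M$.

(b) A function $\phi$ from $bd_2$-tuples of pieces to blocks with the following property. Take any $c\le M$ distinct inputs. Let $z_j$ be the dimension spanned by all rows of their $j$-th pieces, and $z_0$ the dimension spanned by all rows of their outputs. Then
$$ck<1+z_0+\frac{s'}s\sum_{j\ge1}z_j .\tag{5}$$

*Proof.* Here $O(1)$ denotes a quantity independent of $s$.

(a) Choose the maps at random, and first consider $W\subseteq\mathbb F^s$ of dimension $1\le e\le M$. There are $O(1)\,p^{se}$ choices of $W$ and subspaces $W_j\subseteq W$ of total dimension more than $\sigma d_2e$. For each choice, the probability that every $\pi_j$ kills $W_j$ is at most $p^{-s'\sigma d_2e}=p^{-2se}$. A union bound handles this case.

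For a space $W$ of blocks, let $W^{(i)}$ consist of the $i$-th rows of those members whose earlier rows vanish. Then $\dim W=\sum_i\dim W^{(i)}$ and $(W\cap\ker\pi_j)^{(i)}\subseteq W^{(i)}\cap\ker\pi_j$. Sum over $i$.

(b) Choose $\phi$ at random. Fix $c$ and dimensions violating (5), for which there are $O(1)$ choices. Specifying bases and then coefficients shows that at most $O(1)\,p^{s(ck-1)}$ tuples of input-output pairs have these dimensions. Each tuple with distinct inputs lies on the graph of $\phi$ with probability $p^{-cks}$. The total probability is $O(p^{-s})$. ∎

These objects have constant size and are found by exhaustive search.

**Encoding.** Put $n_1=\lfloor n/(b+1)\rfloor$. Pad with $O(1)$ zeros wherever divisibility requires it.

1. Encode the message as $c\in C_0$, and set $x=(c,G(c))$ with $G$ from Lemma 8.
2. Cut $C_1(x)$ into $bn_1$ *data blocks* $X_u(x)$.
3. Place these on the left side of a $\lambda_2$-expander. Block $u$ sends the piece $\pi_j(X_u(x))$ along its $j$-th edge.
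4. Split the right vertices into $n_1$ groups of size $b$. Apply $\phi$ to the pieces received by each group, obtaining $n_1$ *hash blocks*.
5. Add zero blocks to make $n$ blocks in total. Multiply each by a $d_1\times k$ Vandermonde matrix. Any $k$ of the resulting rows determine the block and span its row space.
6. Send these $d_1$ rows along the edges of a $\lambda_1$-expander, as in [AEL]. The $i$-th code symbol is the tuple of rows received by right vertex $i$.

The rate is at least
$$(1-1/b)^5\,k/d_1-o(1)\ge(1-7/b)\tau-o(1)\ge\tau-\varepsilon$$
for large $n$.

### 6.4 The list size

Suppose $M$ codewords each agree with given lists in at least $\tau n$ positions. Let $S$ be the set of their vectors $x$. For each group $g$, let $c_g$ be the number of distinct inputs to $\phi$ that it receives as $x$ ranges over $S$. We bound $\sum_gc_g$ from both sides.

**Lower bound.** Steps 2 and 3 are linear in $x$. Let $K_v$ be the kernel of the map from $x$ to the pieces received by vertex $v$. We claim that
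$$\mathbb E_v\dim(W\cap K_v)\le2\sigma\dim W\qquad\text{whenever }\dim W\le M.\tag{6}$$
This is the local-to-global principle for subspace designs from [GGH]. We prove it by induction on $\dim W$.

Let $W\ne0$. By the distance of $C_1$, the kernel of $X_u$ on $W$ is proper for at least a $\delta$ fraction of $u$. So it equals one fixed $W'\subsetneq W$ for a set $A$ of blocks of density at least $\delta p^{-M^2}$.

Let $f(v)\le M$ be the dimension of the image of $W\cap K_v$ in $W/W'$. For $u\in A$, the map $X_u$ identifies $W/W'$ with a space of blocks. Lemma 10(a) gives $\mathbb E_{v\sim u}f(v)\le\sigma\dim(W/W')$. By (4),
$$\mathbb Ef\le\sigma\dim(W/W')+\frac{\lambda_2M}{\sqrt{\delta p^{-M^2}}}\le2\sigma\dim(W/W').$$
Since $\dim(W\cap K_v)=\dim(W'\cap K_v)+f(v)$, induction proves (6).

Lemmas 8 and 9 now give $\mathbb E_v|S\bmod K_v|\ge M/2$. A group distinguishes at least as many points as each of its vertices. Hence
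$$\sum_gc_g\ge n_1M/2.\tag{7}$$

**Upper bound.** Call a block *bad for $x$* if fewer than $k$ of its edges in step 6 reach positions where the codeword of $x$ agrees with the lists. By (4), at most a $(\lambda_1b/\tau)^2$ fraction of blocks are bad for a given $x\in S$. So at most $n/(4b^2M)\le n_1/M$ blocks are bad for some $x\in S$.

Let $z_u$ be the dimension spanned by all rows of block $u$ as $x$ ranges over $S$. Always $z_u\le Md_1$. If $u$ is bad for no $x\in S$, these rows lie in the span of the at most $\ell d_1$ rows that the lists propose for its edges. In that case $z_u\le\ell d_1$. Consequently
$$\sum_{u\text{ hash}}z_u\le2\ell d_1n_1,\qquad\sum_{u\text{ data}}z_u\le2\ell d_1bn_1 .$$

Each data block $u$ contributes $d_2$ pieces, and the rows of each piece span dimension at most $z_u$ as $x$ ranges over $S$. Summing (5) over groups and using $d_2s'/s=8T$ gives
$$k\sum_gc_g<n_1+2\ell d_1n_1+16T\ell d_1bn_1\le19\,T\ell d_1bn_1 .$$
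With (7) and $k\ge\tau d_1/2$, this yields $M<76\,Tb\ell/\tau$, contradicting the choice of $M$.

### 6.5 Decoding

For each data block, try every choice of $k$ edges and one list entry on each. This gives at most $(2\ell)^{d_1}$ candidates per block. For any codeword in the output list, the true block is a candidate in all but at most $n_1/M$ places.

The code $C_1$ is systematic, so the symbols of $c$ fill at least $bn_1/2$ data blocks. No symbol straddles two blocks, because $w_0$ divides $s$. We therefore obtain input lists for $C_0$ with error fraction at most $2/(bM)\le1/(2b)$.

Run the decoder of Theorem 1, re-encode its outputs, and keep those with enough agreements. This takes deterministic time $\mathrm{poly}(n)$. ∎
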